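\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Qeq}{Q^{\mathrm{eq}}}

\title{Long-time statistics of the Rayleigh gas mixture model\\[4pt]
\large Fluctuations and large deviations on arbitrary time intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

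\begin{document}
\maketitle

\begin{abstract}
We study the tagged particles of the nonideal Rayleigh gas in the grand canonical mixture model of Foug\`eres, whose fluctuations and large deviations were known on short times. We prove a full large deviation principle on every finite time interval, for any diverging number of tagged particles that is small compared with the size of the gas. It holds for whole trajectories, its lower bound carries no restriction, and the tagged density only needs one Gaussian moment. In the same range of scalings, we prove the convergence of the fluctuation process on every finite interval, under a growth condition met by all bounded or polynomial perturbations.

Both results come from an exponential bound, valid on long times, on the number of trajectories that change when particles are inserted in the gas.
\end{abstract}

\section{Introduction: model and main results}

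\subsection{Mathematical context}

Lanford's theorem~\cite{Lanford,GST} derives the Boltzmann equation from hard spheres during a fraction of the mean free time. This restriction can be lifted for a tagged particle in a gas at equilibrium: van Beijeren, Lanford, Lebowitz and Spohn~\cite{BLLS} obtained in 1980 the linear Rayleigh--Boltzmann equation for all times. Bodineau, Gallagher and Saint-Raymond~\cite{BGS} made this convergence quantitative by discarding the collision trees that grow too fast, and Foug\`eres~\cite{F24} improved the rate.

Beyond the law of large numbers, Bodineau, Gallagher, Saint-Raymond and Simonella~\cite{BGSS23} described the fluctuations and large deviations of a hard sphere gas on short times. The fluctuations have since been controlled on long times in two situations. The first one is equilibrium~\cite{BGSS24}. The second one, which builds on the work of Deng, Hani and Ma~\cite{DHM}, concerns the finite-dimensional laws of a one-species gas in $\R^3$ with smooth data~\cite{OAI}. To our knowledge, no large deviation principle was available beyond Lanford's time.

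In 2026, Foug\`eres introduced a mixture in which about $\lambda$ tagged particles move among about $\mu$ particles at equilibrium. He proved the long-time convergence of its correlation functions when $\lambda\lesssim|\log\eps|^{1-\alpha}$, where $\eps$ is the diameter of the spheres~\cite{F26a}. For all $1\ll\lambda\ll\mu$, he then obtained Gaussian fluctuations and large deviation bounds~\cite[Theorems 1.1 and 1.2]{F26b}. These two theorems hold on a short time interval, and the lower bound is restricted to strong solutions of a biased Boltzmann equation. The present paper removes both restrictions from the large deviation theorem. It removes the time restriction from the fluctuation theorem, under a stronger growth condition on the initial perturbation.

We do not expand cumulants. Instead we run the gas twice, with and without some inserted particles, and we follow the particles on which the two runs may disagree. Such comparisons are classical in statistical mechanics, under the name of damage spreading. Our change of variables and our time cutting are those used by Pulvirenti and Simonella~\cite{PS}, in the line of~\cite{BGS}, to get stretched exponential tails for the backward cluster of a particle at equilibrium. The new point is that an exponential bound, stated for two runs and for \emph{all} insertions at once, implies itself under a small exponential weighting of the trajectories. It therefore holds under the weighted measures that govern both the perturbed gas and its large deviations.

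Section~\ref{sec:infl} proves this bound, and Section~\ref{sec:geom} discards recollisions. Section~\ref{sec:cgf} identifies the law of a typical trajectory and the limit of the cumulant generating function. Section~\ref{sec:proofs} deduces the main theorems. An appendix recalls a Poincar\'e inequality for the initial state.

\subsection{Microscopic hard sphere model}

Fix $d\ge2$, an inverse temperature $\beta>0$ and an arbitrary time $T>0$. A particle is a point $z=(x,v)$ of $\mD=\mathbb T^d\times\R^d$, with $\mathbb T^d=\R^d/\mathbb Z^d$. Particles stay at distance at least $\eps$ and move freely between collisions. When $(x,v)$ meets $(x+\eps\nu,v_*)$, with $\nu\in\mathbb S^{d-1}$ and $\langle v-v_*,\nu\rangle>0$, the velocities become
\begin{equation}\label{eq:coll}
v'=v-\langle v-v_*,\nu\rangle\nu,\qquad v_*'=v_*+\langle v-v_*,\nu\rangle\nu .
\end{equation}
We say that the dynamics is \emph{defined} if it has finitely many collisions, all binary and non-grazing. This holds for almost every initial state~\cite{Alexander,GST}. Each particle then has a path $\gamma$ in the Skorokhod space $\mX=D([0,T],\mD)$.

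\subsection{Statistical grand canonical description}

Let $M(v)=(\beta/2\pi)^{d/2}e^{-\beta|v|^2/2}$, and let $\varphi_0\ge0$ be measurable on $\mD$, with $\int M\varphi_0<\infty$. Each particle carries a label $\ell_i\in\{0,1\}$, and is \emph{tagged} if $\ell_i=1$. As in~\cite{F26a,F26b}, the initial law $\Pro$ has, on configurations of $N\ge0$ particles, a density proportional to
\begin{equation}\label{eq:init}
\frac1{N!}\prod_{i=1}^N M(v_i)\bigl(\mu\ind_{\ell_i=0}+\lambda\varphi_0(z_i)\ind_{\ell_i=1}\bigr)\prod_{i<j}\ind_{|x_i-x_j|>\eps}.
\end{equation}
The limit $\eps\to0$ is taken in the scaling
\begin{equation}\label{eq:S}
\mu\eps^{d-1}=1,\qquad\lambda\to\infty,\qquad p:=\lambda/\mu\to0 .\tag{$S$}
\end{equation}
The empirical measure of the tagged paths and its fluctuation field are
\[
\tilde\pi^\eps=\frac1\lambda\sum_{i:\,\ell_i=1}\delta_{\gamma_i},\qquad
\zeta^\eps=\sqrt\lambda\,\bigl(\tilde\pi^\eps-\E\tilde\pi^\eps\bigr).
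\]
For a measure $m$ on $\mX$ we write $m[H]=\int H\,\dd m$, and $m_t$ for its image under $\gamma\mapsto\gamma(t)$. Thus $\tilde\pi^\eps_t$ and $\zeta^\eps_t$ are the objects studied in~\cite{F26b}. The set of finite positive measures on a space $E$ is denoted by $\mM(E)$.

\subsection{Linear Rayleigh--Boltzmann process}

Set $B(v;\dd\nu\,\dd v_*)=\langle v-v_*,\nu\rangle_+M(v_*)\,\dd\nu\,\dd v_*$. Let $P_z$ be the law of the Markov process started from $z$ that moves freely and jumps from $v$ to $v'$ with intensity $B(v;\cdot)$. Define
\[
Q=\int M(v)\varphi_0(z)\,P_z\,\dd z,\qquad \Qeq=\int M(v)\,P_z\,\dd z .
\]
The marginal $Q_t$ has density $M\varphi(t)$, where $\varphi$ solves the Rayleigh--Boltzmann equation
\[
\partial_t\varphi+v\cdot\nabla_x\varphi=\int[\varphi(v')-\varphi(v)]\,B(v;\dd\nu\,\dd v_*),\qquad\varphi(0)=\varphi_0 .
\]

\subsection{Main results: fluctuations and large deviations}

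\begin{theo}[Fluctuations on any time interval]\label{theo:fluct}
For every $T>0$ there is $a_T>0$, depending only on $d,\beta,T$, such that the following holds in the scaling~\eqref{eq:S} whenever $\varphi_0\le Ae^{a_T|v|^2}$ for some constant $A$.
\begin{enumerate}
\item[(i)] For every bounded measurable $H:\mX\to\R$, one has $\E\,e^{\zeta^\eps[H]}\to e^{Q[H^2]/2}$.
\item[(ii)] For $\phi_1,\dots,\phi_n\in\mathcal C^1_c(\mD)$, the process $(\zeta^\eps_t[\phi_i])_{i\le n}$ converges in law in $D([0,T],\R^n)$ to a continuous centered Gaussian process, with covariance
\[
\E\bigl[\zeta_s[\phi_i]\,\zeta_t[\phi_j]\bigr]=\int\phi_i(\gamma(s))\,\phi_j(\gamma(t))\,\dd Q(\gamma).
\]
\end{enumerate}
\end{theo}

At equal times the covariance is $\int M\varphi(t)\phi_i\phi_j$, as in~\cite{F26b}. If $\varphi_0\le e^{o(|v|^2)}$, and in particular if $\varphi_0$ is bounded or grows polynomially, the theorem holds for all $T$. The short-time statement of~\cite{F26b} allows the faster growth $e^{\beta|v|^2/4}$, and we do not prove long-time Gaussian fluctuations for such data.

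The large deviation principle needs no condition of this kind. For $m\in\mM(\mX)$, let
\[
\mathrm{Ent}(m)=\int(f\log f-f+1)\,\dd Q\quad\text{if }m=fQ,\qquad\mathrm{Ent}(m)=+\infty\quad\text{otherwise}.
\]
Let $\mathbb B$ be the space of bounded continuous functions $g$ on $[0,T]\times\mD$ whose transport derivative $(\partial_s+v\cdot\nabla_x)g$ is bounded and continuous. For a flow $\fm\in\mathrm{Traj}:=D([0,T],\mM(\mD))$, with $\mM(\mD)$ endowed with the weak topology, set
\[
\{g,\fm\}=\fm_T[g(T)]-\int_0^T\fm_s[(\partial_s+v\cdot\nabla_x)g(s)]\,\dd s,\qquad
\mathbf\Lambda(\fm)=\sup_{g\in\mathbb B}\Bigl(\{g,\fm\}-Q[e^{H_g}-1]\Bigr),
\]
where $H_g(\gamma)=\{g,(\delta_{\gamma(s)})_s\}$. This is the Legendre transform considered in~\cite{F26b}, normalized so as to vanish at $M\varphi$.

\begin{theo}[Large deviations on any time interval]\label{theo:LD}
Assume that $\int M\varphi_0\,e^{a|v|^2}\dd z<\infty$ for some $a>0$. For every $T>0$, the following holds in the scaling~\eqref{eq:S}.
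\begin{enumerate}
\item[(i)] The measures $\tilde\pi^\eps$ satisfy a large deviation principle in $\mM(\mX)$, at speed $\lambda$, with good rate function $\mathrm{Ent}$. This holds for the weak topology, and also for the topology and $\sigma$-field generated by all bounded measurable observables.
\item[(ii)] For every closed set $\mathbf F$ and every open set $\mathbf O$ of $\mathrm{Traj}$, in the Skorokhod topology,
\begin{align*}
\limsup_{\eps\to0}\frac1\lambda\log\Pro\bigl((\tilde\pi^\eps_t)_{t\le T}\in\mathbf F\bigr)&\le-\inf_{\mathbf F}\mathbf\Lambda,\\
\liminf_{\eps\to0}\frac1\lambda\log\Pro\bigl((\tilde\pi^\eps_t)_{t\le T}\in\mathbf O\bigr)&\ge-\inf_{\mathbf O}\mathbf\Lambda .
\end{align*}
Moreover $\mathbf\Lambda$ is a good rate function, and $\mathbf\Lambda(\fm)=\inf\{\mathrm{Ent}(m):m_t=\fm_t\text{ for all }t\}$.
\end{enumerate}
\end{theo}

By the last formula and the inequality $m[H]\le\mathrm{Ent}(m)+Q[e^H-1]$, adding unbounded observables to $\mathbb B$, as is done in~\cite{F26b}, does not change $\mathbf\Lambda$. The proof also gives an estimate at speed $\mu$ for the whole gas.

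\begin{theo}[Exponential concentration at equilibrium]\label{theo:conc}
Take $\lambda=0$ in~\eqref{eq:init}. For every $T>0$ there are $c,C>0$ such that, for $\eps$ small, every measurable $H:\mX\to[-1,1]$ and $C\eps^c\le r\le1$,
\[
\Pro\Bigl(\Bigl|\frac1\mu\sum_iH(\gamma_i)-\Qeq[H]\Bigr|\ge r\Bigr)\le2e^{-cr^2\mu}.
\]
\end{theo}

\section{Influence of inserted particles}\label{sec:infl}

From now on $c,C$ denote positive constants that depend only on $d,\beta,T$, and $\eps$ is small enough. We set
\[
\theta=\beta/8,\qquad w(z)=1+|v|^2 .
\]
The \emph{weight} of a family of particles is the sum of their values of $w$. Collisions conserve it, and it bounds the number of particles.

\subsection{Weighted equilibrium measures}

Let $\Pi$ be the finite measure on unlabelled hard sphere configurations with density $\mu^NM^{\otimes N}/N!$. It is invariant under the flow and under velocity reversal. We identify a configuration with the set $\omega$ of its paths on $[0,T]$, and we write $\omega_t$ for the state at time $t$. For $h:\mX\to\R$, define
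\[
F_h(\omega)=\sum_{\gamma\in\omega}h(\gamma),\qquad Z(h)=\int e^{F_h}\,\dd\Pi,\qquad\dd\Pro_h=Z(h)^{-1}e^{F_h}\,\dd\Pi .
\]
Summing over the labels in~\eqref{eq:init} gives, with $\varphi_0$ evaluated at $\gamma(0)$,
\begin{equation}\label{eq:ratio}
\E\,e^{\lambda\tilde\pi^\eps[H]}=\frac{Z\bigl(\log(1+p\varphi_0e^H)\bigr)}{Z\bigl(\log(1+p\varphi_0)\bigr)} .
\end{equation}
Since $p\to0$, only small functions $h$ will be needed.

\begin{defi}[Small tilts]
For $0<\eta\le\delta$, the class $\mA_\delta(\eta)$ consists of the measurable functions $h(\gamma)=h_0(\gamma(0))+h_1(\gamma)$ with
\[
0\le h_0(z)\le\log\bigl(1+\eta e^{\delta|v|^2}\bigr),\qquad|h_1|\le\eta .
\]
We write $\mA_\delta=\mA_\delta(\delta)$. Note that $h_0\le\delta w$ and $h_0\le\eta e^{\delta w}$.
\end{defi}

The parameter $\delta>0$ will be decreased finitely many times, in terms of $d,\beta,T$ only. The other constants do not depend on it.

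For a set $S$ of particles and a time $t$, let $\omega\oplus_tS$ be the system whose state at time $t$ is $\omega_t\cup S$. Put $J_S=\exp(F_h(\omega\oplus_tS)-F_h(\omega))$ if there is no overlap and this system is defined on $[0,T]$, and $J_S=0$ otherwise. The invariance of $\Pi$, and the usual formula for its flux through the contact surface, give
\begin{align}
\E_h\sum_{\gamma\in\omega}G(\gamma)&=\mu\int\dd z\,M(v)\,\E_h\bigl[J_{\{z\}}\,G(\gamma_z)\bigr]\qquad\text{for each }t,\label{eq:mecke}\\
\E_h\sum_{\gamma\in\omega}\ \sum_{t\text{ jump of }\gamma}G(t,\gamma)&=\mu\int_0^T\dd t\int\dd z\,M(v)\int B(v;\dd\nu\,\dd v_*)\,\E_h\bigl[J_{\{z,y\}}\,G(t,\gamma_z^y)\bigr].\label{eq:flux}
\end{align}
Here $y=(x+\eps\nu,v_*)$, the pair $\{z,y\}$ is the state just before the collision, and $\gamma_z$, $\gamma_z^y$ are the paths of $z$ in $\omega\oplus_t\{z\}$ and $\omega\oplus_t\{z,y\}$. For almost all parameters, these systems are almost surely defined when there is no overlap.

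\subsection{Sources and affected particles}

A \emph{forward source} $S$ is a finite family of particles $z_k$ with insertion times $t_k\in[0,T]$. Its weight is $w(S)=\sum_kw(z_k)$. Let $\omega^S$ be the system that starts from $\omega_0$, follows the hard sphere dynamics, and receives $z_k$ at time $t_k$. We say that $\omega$ is \emph{compatible} with $S$ if no insertion creates an overlap (contact is allowed) and $\omega^S$ is defined up to time $T$.

\emph{By convention, an event involving a source includes compatibility, and a random variable involving a source is zero when compatibility fails.}

\begin{defi}[History of a source]
Run the two copies $\omega$ and $\omega^S$ side by side. The inserted particles are \emph{affected}. A particle of $\omega$ is \emph{intact} until it first touches an affected particle in at least one copy. This contact is an \emph{encounter}, after which the particle is affected in both copies.

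The \emph{history} $\mH_t$ lists the encounters up to time $t$: their times $s_j$, the spheres that are touched, and the incoming states $y_j$ of the intact particles. We set
\[
W_t=w(S)+\sum_{s_j\le t}w(y_j),\qquad W=W(S,\omega)=W_T .
\]
\end{defi}

By induction on the collisions, a particle has the same path in both copies as long as it is intact. In each copy, the affected particles have weight at most $W_t$ at time $t$. \emph{Backward sources} are defined in the same way, starting from $\omega_T$ and reversing time.

Let $S^-$ be a backward source and $S^+$ a forward source, both compatible with $\omega$ and inserting the same additional particles. We say that $\omega'$ is \emph{obtained from $\omega$ by $(S^-,S^+)$} if $\omega'_0=\omega^{S^-}_0$ and if the particles affected by neither source have the same path in $\omega$ and $\omega'$. For instance, $\omega\oplus_tS$ is obtained from $\omega$ by inserting $S$ at time $t$ in both directions. Writing $W^\pm=W(S^\pm,\omega)$, we then have, for $h\in\mA_\delta(\eta)$,
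\begin{equation}\label{eq:compare}
|F_h(\omega')-F_h(\omega)|\le3\min\bigl(\delta,\ \eta e^{\delta W^-}\bigr)\,(W^-+W^+).
\end{equation}
Indeed, at most $W^-+W^+$ paths change or are added, which bounds the contribution of $h_1$. The initial states that change have weight at most $W^-$ in either system, which bounds that of $h_0$.

\subsection{History measure}

We work with a forward source; the backward case is symmetric. Given $S$ and the past encounters, the affected particles of each copy form a closed system, whose motion is known until the next encounter. Let $m_S^t$ be the measure on histories in $[0,t]$ that gives mass one to the empty history, and in which each successive encounter is integrated against
\begin{equation}\label{eq:kernel}
\sum_{(x,u)}\langle u-v,\nu\rangle_+\,M(v)\,\dd s\,\dd\nu\,\dd v,\qquad y=(x+\eps\nu,v).
\end{equation}
The sum runs over the affected spheres of both copies at time $s$. We keep only the histories for which both affected systems are defined and free of overlaps. This measure is not a probability, since it ignores the cost of having no other encounter.

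Let $\tilde\omega$ be the system on $[0,T]$ whose state at time $t$ consists of the particles that are still intact at that time.

\begin{lemm}[Change of variables]\label{lem:cv}
For every source $S$, time $t$ and measurable $\Phi\ge0$,
\[
\int\Phi(\mH_t,\tilde\omega)\,\dd\Pi(\omega)\le\int m_S^t(\dd\mH)\int\Phi(\mH,\omega)\,\dd\Pi(\omega).
\]
\end{lemm}

\begin{proof}
This is the change of variables of~\cite[Section 3.1]{PS}, with two copies. We show by induction on $j$ that the first $j$ encounters, together with the intact state just after $s_j$, have a joint distribution bounded by the product of $j$ kernels~\eqref{eq:kernel} and of $\Pi$.

Fix the first $j-1$ encounters. Until the next one, the affected spheres are obstacles with prescribed piecewise linear motions. The intact particles follow their own hard sphere flow, which preserves $\Pi$. Consider the intact states whose next encounter occurs on the obstacle $(x,u)$ with parameters in $\dd s\,\dd\nu\,\dd v$, the other particles being in $\dd\omega'$ at time $s$. Their measure is at most the flux of $\Pi$ through the moving contact surface, hence at most
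\[
\mu\eps^{d-1}\langle u-v,\nu\rangle_+M(v)\,\dd s\,\dd\nu\,\dd v\ \Pi(\dd\omega').
\]
The factor $\mu$ comes from the choice of the particle, since $N\mu^N/N!=\mu\cdot\mu^{N-1}/(N-1)!$. The inequality comes from dropping the exclusion constraints and the absence of earlier contacts. As $\mu\eps^{d-1}=1$, this is the induction step. Grazing encounters have measure zero, and so do encounters simultaneous with an insertion, another encounter or another collision. A contact that occurs in both copies is counted twice, which is harmless. Finally, the flow from the last encounter to time $t$ preserves $\Pi$.
\end{proof}

Since $|u-v|\le w(u)w(v)$, the kernel~\eqref{eq:kernel}, summed over spheres and angles, is at most
\[
W_{s^-}\,\dd s\,\kappa(\dd v),\qquad\kappa(\dd v)=2|\mathbb S^{d-1}|\,w(v)M(v)\,\dd v .
\]
We set $C_0=\int e^{2\theta w}\,\dd\kappa$, which is finite.

\begin{lemm}[Rough bounds]\label{lem:rough}
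For every $L>0$ one has $m_S^t(W_t\le L)\le e^{C_0TL}$, and the same bound holds for the continuations of any given history. If $\tau\le\min(t,\theta/(2C_0))$, then
\[
\int\ind_{W_{t-\tau}\le L}\,e^{\theta W_t}\,\dd m_S^t\le2e^{(C_0T+2\theta)L}.
\]
\end{lemm}

\begin{proof}
While the weight is at most $L$, the total rate is at most $C_0L$. Histories with $n$ encounters thus have mass at most $(C_0TL)^n/n!$, which proves the first claim.

For the second one, fix the history up to $t-\tau$. Consider $n$ further encounters with velocities $v_j$, and put $W'=L+\sum_jw(v_j)\ge W_t$. As $(W')^n/n!\le\theta^{-n}e^{\theta W'}$, their contribution is at most
\[
\frac{\tau^n}{n!}\int(W')^ne^{\theta W'}\,\dd\kappa^{\otimes n}\le\Bigl(\frac\tau\theta\Bigr)^n\int e^{2\theta W'}\,\dd\kappa^{\otimes n}\le2^{-n}e^{2\theta L}.
\]
It remains to sum over $n$ and to use the first claim on $[0,t-\tau]$.
\end{proof}

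To pass from $\Pi$ to $\Pro_h$, we observe that \emph{a history is itself a source}. Running $\tilde\omega$ backwards, and inserting $y_j$ at time $s_j$, reproduces the motion of the intact particles on $[0,t]$. Call this backward source $S^-(\mH_t)$. Running $\tilde\omega$ forwards, after inserting at time $t$ the affected particles of the copy $\omega$, reproduces $\omega$ on $[t,T]$. Call this forward source $S^+(\mH_t)$.

Both sources depend only on the history, and both have weight at most $W_t$. Moreover $\omega$ is obtained from $\tilde\omega$ by $(S^-,S^+)$. Lemma~\ref{lem:cv} and~\eqref{eq:compare} therefore give, for $h\in\mA_\delta$,
\begin{equation}\label{eq:tilted}
\E_h\bigl[\Phi(\mH_t,\tilde\omega)\bigr]\le\int m_S^t(\dd\mH)\ \E_h\bigl[\Phi(\mH,\omega)\,e^{3\delta(W^-+W^+)}\bigr],\qquad W^\pm=W(S^\pm(\mH),\omega).
\end{equation}
When $S$ is a backward source, the same formula holds with the descriptions of $S^-$ and $S^+$ exchanged.

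\subsection{Bounding the influence on long times}

\begin{prop}[Exponential bound on the influence]\label{prop:main}
There are $\delta_0,c_0,C_1>0$, depending only on $d,\beta,T$, such that for every $h\in\mA_{\delta_0}$ and every forward or backward source $S$,
\[
\E_h\bigl[e^{sW(S,\omega)}\bigr]\le e^{C_1s\,w(S)}\qquad\text{for }0\le s\le c_0 .
\]
\end{prop}

\begin{proof}
Choose an integer $K$ such that $\tau=T/K\le\theta/(2C_0)$, and set
\[
R=\frac{2(C_0T+2\theta+1)}\theta,\qquad c_0=\frac1{2R^K},\qquad\delta_0=\frac{c_0}6\min\Bigl(\frac12,\theta\Bigr).
\]
Fix $\eps$ and $h$, and consider the supremum over all forward and backward sources
\[
X=\sup_S\ e^{-w(S)/2}\,\E_h\bigl[e^{c_0W(S,\omega)}\bigr].
\]
The empty source shows that $X\ge1$. Moreover $X<\infty$: we have $W\le w(S)+w(\omega_0)$, $c_0\le1/2$ and $c_0+\delta_0<\beta/2$, and the number of spheres is bounded at fixed $\eps$. We now bound $X$ in terms of itself.

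\emph{First step: cost of the tilt.} By the Cauchy--Schwarz and Jensen inequalities, the factor appearing in~\eqref{eq:tilted} satisfies
\[
\E_h\bigl[e^{3\delta_0(W^-+W^+)}\bigr]\le\bigl(Xe^{W_t/2}\bigr)^{6\delta_0/c_0}\le X^{1/2}e^{\theta W_t/2}.
\]

\emph{Second step: fast growth is rare.} By~\eqref{eq:tilted}, Lemma~\ref{lem:rough} and the choice of $R$,
\[
\Pro_h\bigl(W_{t-\tau}\le L,\ W_t>RL\bigr)\le X^{1/2}e^{-\theta RL/2}\cdot2e^{(C_0T+2\theta)L}=2X^{1/2}e^{-L}.
\]
Let $L\ge w(S)=W_0$. If $W>R^KL$, there is a first $k\in\{1,\dots,K\}$ with $W_{k\tau}>R^kL$. Applying the last bound with $R^{k-1}L$ in place of $L$, and summing over $k$, we find
\[
\Pro_h(W>R^KL)\le2KX^{1/2}e^{-L}.
\]

\emph{Last step: closing the estimate.} Integrating this tail gives
\[
\E_h\bigl[e^{c_0W}\bigr]\le e^{w(S)/2}+\int_{w(S)}^\infty\frac{e^{L/2}}2\cdot2KX^{1/2}e^{-L}\,\dd L\le e^{w(S)/2}+2KX^{1/2}.
\]
The same holds for backward sources. Hence $X\le1+2KX^{1/2}$, and so $X\le(1+2K)^2$. A nonempty source has $w(S)\ge1$, so the proposition holds for $s=c_0$ with $C_1c_0=\frac12+2\log(1+2K)$. Jensen's inequality gives the other values of $s$.
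\end{proof}

Set $c_1=\min(c_0,\theta/C_1)$, and assume from now on that $\delta\le\min(\delta_0,c_1/16,\theta,1)$. For $h\in\mA_\delta$ and any source,
\begin{equation}\label{eq:c1}
\E_h\bigl[e^{c_1W}\bigr]\le e^{\theta w(S)}.
\end{equation}

\begin{coro}\label{cor:main}
Let $h\in\mA_\delta$.
\begin{enumerate}
\item[(i)] For every source $S$, every set $\mathcal E$ of histories on $[0,T]$ and every $L>0$,
\[
\Pro_h(\mH_T\in\mathcal E)\le e^{\theta w(S)-c_1L}+e^{\theta L}\,m_S^T\bigl(\mathcal E\cap\{W\le L\}\bigr).
\]
\item[(ii)] Insert one particle $z$ at time $0$. Let $V$ be the total weight, at time $0$, of all the particles that are affected by time $T$, including $z$. Then $\E_h[e^{c_2V}]\le Ce^{2\theta w(z)}$ for some $c_2>0$ depending only on $d,\beta,T$.
\end{enumerate}
\end{coro}

\begin{proof}
For (i), use~\eqref{eq:c1} on $\{W>L\}$. On $\{W\le L\}$ use~\eqref{eq:tilted}, where the expectation of the exponential factor is at most $e^{\theta L}$ by Cauchy--Schwarz and~\eqref{eq:c1}.

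For (ii), take $t=T$ in~\eqref{eq:tilted}. The affected particles of $\omega$ are those inserted by $S^-$, so $V\le w(z)+W^-$. Bounding $\ind_{W^->u}$ by $e^{c_1(W^--u)/4}$, we get in the same way
\[
\Pro_h\bigl(V>w(z)+u\bigr)\le e^{\theta w(z)-c_1L}+e^{(C_0T+\theta)L-c_1u/4}.
\]
Taking for $L$ a small multiple of $u$ bounds this by $2e^{\theta w(z)-cu}$, which gives the claim.
\end{proof}

\section{Geometric control of recollisions}\label{sec:geom}

We now show that, for a source of one or two particles, the affected particles move freely between encounters with high probability. The argument is the classical one for a first recollision~\cite{GST}, applied to both copies.

Consider a pair $\{z,y\}$ as in~\eqref{eq:flux}, used as a backward source, so that its two particles separate. We call it \emph{regular} if $|v-v_*|>\eps^{1/4}$ and if their backward free flights do not touch again within time $T$.

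Each affected particle \emph{descends} from an inserted particle through the successive encounters. We call a history \emph{simple} if:
\begin{itemize}
\item each encounter involves only one affected sphere, in one copy;
\item affected spheres of the same copy collide only at encounters;
\item spheres that descend from different inserted particles never touch after the insertion, whether or not they belong to the same copy.
\end{itemize}

\begin{prop}[Recollisions are rare]\label{prop:geom}
Let $h\in\mA_\delta$, and let $S$ be a single particle or a regular pair. For every interval $I\subset[0,T]$, possibly empty,
\[
\Pro_h\bigl(\text{the history is not simple, or has an encounter in }I\bigr)\le Ce^{\theta w(S)}(\eps+|I|)^c .
\]
Moreover, the pairs that are not regular have measure at most $C\eps^c$ for $M(v)\,\dd z\,B(v;\dd\nu\,\dd v_*)$.
\end{prop}

\begin{proof}
We orient time in the direction of the source, and we first work on $\{W\le L\}$, with $L\ge1$. Call \emph{line} the free flight of an affected particle in one copy. At most $2L$ lines are present at a time, and their speeds are at most $\sqrt L$.

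An encounter on the line $(x,u)$, with parameters $(\nu,v)$, replaces this line by three new ones. Two of them, $(x,u')$ and $(x+\eps\nu,v')$, belong to the copy where the collision occurs. The third one, $(x+\eps\nu,v)$, belongs to the other copy. We call the encounter \emph{bad} if one of the following holds:
\begin{enumerate}
\item[(a)] another line is within distance $\sqrt\eps$ of $x$ at that time;
\item[(b)] a new line has relative speed at most $\eps^{1/4}$ with respect to another line, old or new;
\item[(c)] when all lines are prolonged for a time $T$, a new line comes within distance $\eps$ of an old one, or the two new lines of the same copy touch again.
\end{enumerate}
By induction, a history without bad encounters is simple. Fix such a history. We bound the mass, for~\eqref{eq:kernel}, of a bad next encounter.

\emph{Condition (a).} Two lines with relative speed $b>\eps^{1/4}$ come within distance $\sqrt\eps$ at most $1+2Tb$ times on the torus, each time for a duration at most $2\sqrt\eps/b$. The times concerned thus have measure at most $CL^2\eps^{1/4}$, and (a) has mass at most $CL^3\eps^{1/4}$.

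\emph{Conditions (b) and (c).} Fix the time and the line, with (a) false. Suppose that a new line meets an old one after a time $s$, and let $U$ be their relative velocity. Then $|\xi+sU|\le2\eps$, where $\xi$ is one of at most $CL^{d/2}$ lifts to $\R^d$ of the difference between $x$ and the position of the old line. Since $|\xi|\ge\sqrt\eps$, we have $s|U|\ge\sqrt\eps/2$. For a unit vector $e$ orthogonal to $\xi$, this gives
\[
|\langle U,e\rangle|\le2\eps/s\le8\sqrt{L\eps}.
\]
The same applies to the two new lines of the same copy, with $\xi\in\mathbb Z^d\setminus\{0\}$. Condition (b) gives $|\langle U,e\rangle|\le\eps^{1/4}$ for any fixed unit vector $e$.

Let $P$ be the orthogonal projection on $\nu$. By~\eqref{eq:coll}, at fixed $\nu$, each of these relative velocities is an affine function of $v$. Up to sign, its linear part $\mathsf A$ is one of $\mathrm{Id}$, $P$, $\mathrm{Id}-P$ and $\mathrm{Id}-2P$. Under $M(v)\,\dd v$, the variable $\langle U,e\rangle$ is therefore Gaussian with variance $|\mathsf Ae|^2/\beta$. It follows that
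\[
\int\ind_{|\langle U,e\rangle|\le\sigma}\,M(v)\,\dd v\,\dd\nu\le C\sqrt\sigma\int|\mathsf Ae|^{-1/2}\,\dd\nu\le C\sqrt\sigma .
\]
The cross section is at most $2\sqrt L$. Summing over the lines and the lifts, we find that a bad next encounter has mass at most $CL^C\eps^{1/8}$.

\emph{Conclusion.} An encounter in $I$ has mass at most $C_0L|I|$. We bound the parts of the history before and after the first bad encounter, or the first encounter in $I$, by Lemma~\ref{lem:rough}. The histories to be discarded then have mass at most $Ce^{CL}(\eps^{1/8}+|I|)$ on $\{W\le L\}$. Apply Corollary~\ref{cor:main}(i), with $L$ a small multiple of $\log(1/(\eps+|I|))$. If this $L$ is less than $1$, the claim is trivial.

Finally, the pairs that are not regular and have weight at most $L$ satisfy conditions of the same form on $U=v-v_*$. Their measure is thus at most $CL^C\eps^{1/8}$. We take $L=\log(1/\eps)$ and use the Gaussian decay for heavier pairs.
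\end{proof}

\begin{lemm}[A collision partner does not change the past]\label{lem:past}
If the history of the backward source $S=\{z,y\}$, inserted at time $t$, is simple, then $\gamma_z^y=\gamma_z$ on $[0,t)$.
\end{lemm}

\begin{proof}
On $[0,t)$, form a system out of the intact particles, the descendants of $z$ taken in the copy $\omega^S$, and the descendants of $y$ taken in the copy $\omega$. It contains $z$ but not $y$. At an encounter, the intact particle joins the family of the sphere it touches. It is deflected exactly when this sphere belongs to the copy retained for that family. As the history is simple, the affected spheres of the system have no other contact. The system therefore follows the hard sphere dynamics. Its state at time $t$ is $\omega_t\cup\{z\}$, so it is $\omega\oplus_t\{z\}$.
\end{proof}

\section{Convergence of the cumulant generating function}\label{sec:cgf}

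\subsection{Law of a typical trajectory}

Let $\rho_h[G]=\mu^{-1}\E_h[F_G]$ be the mean empirical measure of the paths under $\Pro_h$. The next statement extends the theorem of~\cite{BLLS} to weighted measures, in total variation. For a background without self-interaction, laws of collision histories are compared in a similar spirit in~\cite{MST}.

\begin{prop}[Limit law of a path]\label{prop:path}
For $h\in\mA_\delta(\eta)$ and every bounded measurable $G$,
\[
\bigl|\rho_h[G]-\Qeq[G]\bigr|\le C(\eta+\eps^c)\|G\|_\infty .
\]
\end{prop}

\begin{proof}
\emph{First step: the insertion factors.} Let $S$ be $\{z\}$ or $\{z,y\}$. By~\eqref{eq:compare} and~\eqref{eq:c1}, $\E_hJ_S\le e^{\theta w(S)}$. Inserting this in~\eqref{eq:mecke} shows that a given sphere overlaps $\omega_t$ with probability at most $C\mu\eps^d=C\eps$. When the insertion is defined, \eqref{eq:compare} gives
\[
|J_S-1|\le3\eta(W^-+W^+)e^{4\delta(W^-+W^+)}\le C\eta\,e^{c_1(W^-+W^+)/2}.
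\]
Hence, for almost all parameters,
\begin{equation}\label{eq:J}
\E_h|J_S-1|\le C(\eta+\eps)\,e^{\theta w(S)}.
\end{equation}
In particular, by~\eqref{eq:mecke}, the initial marginal of $\rho_h$ is within $C(\eta+\eps)$ of $M\,\dd z$ in total variation.

\emph{Second step: the jump rate.} Let $\Phi(t,\gamma,u)$ be bounded and depend on $\gamma$ only through its restriction to $[0,t)$. For a path $\gamma=(x,v)$, define
\[
\mathcal N_\Phi(\gamma)=\sum_{t\text{ jump of }\gamma}\Phi(t,\gamma,v(t))-\int_0^T\dd t\int\Phi(t,\gamma,v')\,B(v(t);\dd\nu\,\dd v_*).
\]
Applying~\eqref{eq:flux} to the sum and~\eqref{eq:mecke} to the integral gives
\[
\rho_h[\mathcal N_\Phi]=\int_0^T\dd t\int\dd z\,M(v)\int B(v;\dd\nu\,\dd v_*)\ \E_h\bigl[J_{\{z,y\}}\Phi(t,\gamma_z^y,v')-J_{\{z\}}\Phi(t,\gamma_z,v')\bigr].
\]
Let $\mathcal B$ be the event that both insertions are defined and that $\gamma_z^y\ne\gamma_z$ on $[0,t)$. The quantity in brackets is at most
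\[
\|\Phi\|_\infty\bigl(|J_{\{z,y\}}-1|+|J_{\{z\}}-1|+2\cdot\ind_{\mathcal B}\bigr)
\]
in absolute value. By~\eqref{eq:J}, Lemma~\ref{lem:past} and Proposition~\ref{prop:geom}, we obtain
\begin{equation}\label{eq:mart}
|\rho_h[\mathcal N_\Phi]|\le C(\eta+\eps^c)\|\Phi\|_\infty .
\end{equation}

\emph{Last step: identification.} Let $U(t,\gamma,u)$ be the expectation of $G$ along the path that follows $\gamma$ on $[0,t)$, and then the Rayleigh--Boltzmann process started from $(x(t),u)$. Choose
\[
\Phi(t,\gamma,u)=U(t,\gamma,u)-U(t,\gamma,v(t^-)),
\]
so that $\|\Phi\|_\infty\le2\|G\|_\infty$. Conditioning on the first jump of the process shows that, between two jumps of $\gamma$, the function $t\mapsto U(t,\gamma,v(t))$ is absolutely continuous with derivative $-\int\Phi(t,\gamma,v')B(v(t);\dd\nu\,\dd v_*)$. At a jump of $\gamma$ it changes by $\Phi(t,\gamma,v(t))$. Therefore
\[
G(\gamma)-P_{\gamma(0)}[G]=\mathcal N_\Phi(\gamma).
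\]
We integrate against $\rho_h$ and conclude with~\eqref{eq:mart} and the first step.
\end{proof}

\subsection{Limit generating function}

If $\|h\|_\infty\le\eta\le\delta$, then $uh\in\mA_\delta(\eta)$ for $0\le u\le1$, and $\frac{\dd}{\dd u}\log Z(uh)=\mu\rho_{uh}[h]$. Proposition~\ref{prop:path} yields
\begin{equation}\label{eq:pressure}
\Bigl|\frac1\mu\log\frac{Z(h)}{Z(0)}-\Qeq[h]\Bigr|\le C\eta(\eta+\eps^c).
\end{equation}
Theorem~\ref{theo:conc} follows from the exponential Chebyshev inequality, with $h=\pm sH$ and $s$ a small multiple of $r$.

\begin{prop}[Convergence of the cumulant generating function]\label{prop:cgf}
Under the assumptions of Theorem~\ref{theo:LD}, for every bounded measurable $H$,
\[
\frac1\lambda\log\E\,e^{\lambda\tilde\pi^\eps[H]}\longrightarrow Q[e^H-1].
\]
If $\varphi_0$ is bounded, the error is $O(p+\eps^c)$.
\end{prop}

\begin{proof}
Suppose first that $\varphi_0$ is bounded. Then $h=\log(1+p\varphi_0e^H)=p\varphi_0e^H+O(p^2)$ uniformly, and~\eqref{eq:pressure} gives
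\[
\log\frac{Z(h)}{Z(0)}=\lambda\,Q[e^H]+O\bigl(\lambda(p+\eps^c)\bigr).
\]
Subtracting the same identity with $H=0$ and using~\eqref{eq:ratio} proves the claim.

In general, write $\varphi_0=\varphi^L+r^L$ with $\varphi^L=\min(\varphi_0,L)$. Put $h^L=\log(1+p\varphi^Le^H)$, so that $0\le h^L\le\eta:=pLe^{\|H\|_\infty}$. We expand
\[
e^{F_h}=\prod_{\gamma\in\omega}\bigl(e^{h^L}+pr^Le^H\bigr),
\]
and we regard the $n$ particles that carry the factor $pr^Le^H$ as a forward source $S$ inserted at time $0$. This source increases the sum of $h^L$ over the other particles by at most $\eta W$. For $\eps$ small, Proposition~\ref{prop:main} therefore gives
\[
1\le\frac{Z(h)}{Z(h^L)}\le\sum_{n\ge0}\frac{(\lambda e^{\|H\|_\infty})^n}{n!}\int(Mr^L)^{\otimes n}(S)\,\E_{h^L}\bigl[e^{\eta W(S,\omega)}\bigr]\,\dd S\le\exp\Bigl(\lambda e^{\|H\|_\infty}\int Mr^Le^{C_1\eta w}\Bigr).
\]
At fixed $L$, we have $C_1\eta\le a$ for $\eps$ small. The same bound holds with $H=0$. Thus, in the limit $\eps\to0$, replacing $\varphi_0$ by $\varphi^L$ changes $\lambda^{-1}\log\E e^{\lambda\tilde\pi^\eps[H]}$ by at most $e^{\|H\|_\infty}\int Mr^Le^{aw}$. This tends to $0$ as $L\to\infty$, and so does the corresponding change in $Q[e^H-1]$.
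\end{proof}

\section{Proof of the fluctuation and large deviation results}\label{sec:proofs}

In Sections~\ref{sec:clt} and~\ref{sec:tight} we prove Theorem~\ref{theo:fluct}, with $a_T=\delta$ and $\delta\le c_2/16$. There the constants $C$ may also depend on $A$.

\subsection{Convergence of the fluctuation field}\label{sec:clt}

Once the labels are forgotten, the gas has law $\Pro_*=\Pro_{h_*}$, where $h_*=\log(1+p\varphi_0(\gamma(0)))$ belongs to $\mA_\delta(pA)$ for $\eps$ small. Given $\omega$, the labels are independent, and $\gamma$ is tagged with probability
\[
q(\gamma)=\frac{p\varphi_0}{1+p\varphi_0}(\gamma(0))\le pAe^{\delta w(\gamma(0))}.
\]
By~\eqref{eq:mecke}, the initial marginal of $\rho_{h_*}$ is at most $M(1+p\varphi_0)$. In particular $\E_*F_q\le C\lambda$.

Let $|H|\le1$ and $|s|\le\delta\sqrt\lambda$. Put $\psi_q(x)=\log(1-q+qe^x)$ and $k=\psi_q(sH/\sqrt\lambda)$. Averaging over the labels gives
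\begin{equation}\label{eq:split}
\log\E\,e^{s\zeta^\eps[H]}=\E_*\bigl[F_{k-sqH/\sqrt\lambda}\bigr]+\mathcal R,\qquad\mathcal R=\log\E_*e^{F_k}-\E_*F_k\ge0 .
\end{equation}
The first term is the noise of the labels, and $\mathcal R$ measures the fluctuations of the gas itself. We have $0\le\psi_q'\le1$, so $|k|\le\delta$. On $[-1,1]$, the first three derivatives of $\psi_q$ are bounded by $3q$.

For $I=(t_1,t_2]$, let $N_I(\gamma)$ be the indicator that $\gamma$ has a jump in $I$. We say that $H$ is \emph{local in $I$} if it depends only on the path up to time $t_2$ and $|H|\le\min(1,|I|+N_I)$.

\begin{lemm}[The gas does not contribute]\label{lem:R}
Set $\sigma=1$ in general, and $\sigma=(\eps+|I|)^c$ if $H$ is local in $I$. If $ps^2\sigma^2$ is small enough, then $\mathcal R\le Cps^2\sigma^2$.
\end{lemm}

\begin{proof}
Insert a particle $z$ at time $0$, and let $D_z=F_k(\omega\oplus_0\{z\})-F_k(\omega)$. Let $\Delta\le2$ be the largest change of $H$ among the affected particles, where the change for $z$ is $|H(\gamma_z)|$. The initial states, and hence the values of $q$, are the same in both copies. With $V$ as in Corollary~\ref{cor:main}(ii), we thus have
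\[
|D_z|\le2\delta V,\qquad|D_z|\le\frac{3|s|}{\sqrt\lambda}\,pA\,Ve^{\delta V}\Delta .
\]
Suppose that $H$ is local in $I$, and that the history is simple with no encounter in $I$. An affected particle is then either still intact at time $t_2$, or free of collisions during $I$ in both copies. Hence $\Delta\le2|I|$.

For $0\le u\le1$, the function $h_*+uk$ belongs to $\mA_\delta$. The Cauchy--Schwarz inequality, Corollary~\ref{cor:main}(ii) and Proposition~\ref{prop:geom} give, after decreasing $c$,
\begin{equation}\label{eq:Gamma}
\Gamma:=\sup_{0\le u\le1}\ \mu\int M(1+p\varphi_0)\,\E_{h_*+uk}\bigl[D_z^2e^{|D_z|}\bigr]\,\dd z\le C\,\frac{\mu p^2s^2}\lambda\,\sigma^2=Cps^2\sigma^2 .
\end{equation}

We now use an iteration due to Aida and Stroock~\cite{AS}. Lemma~\ref{lem:poincare} applies to $\Pro_*$, with $\varrho=\mu M(1+p\varphi_0)\,\dd z$, since a ball of radius $\eps$ in position has mass $O(\eps)$. For $f=e^{uF_k/2}$, inserting $z$ changes $f$ by at most $\frac u2|D_z|e^{|D_z|/2}f$. Therefore
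\[
\E_*e^{uF_k}-\bigl(\E_*e^{uF_k/2}\bigr)^2\le u^2\,\Gamma\ \E_*e^{uF_k}.
\]
If $\Gamma\le1/2$, it follows that $\log\E_*e^{uF_k}\le2u^2\Gamma+2\log\E_*e^{uF_k/2}$. Iterating from $u=1$ gives
\[
\log\E_*e^{F_k}\le4\Gamma+2^n\log\E_*e^{F_k/2^n}.
\]
The last term tends to $\E_*F_k$ as $n\to\infty$, so $\mathcal R\le4\Gamma$.
\end{proof}

For fixed $s$, this lemma and a Taylor expansion in~\eqref{eq:split} give
\[
\log\E\,e^{s\zeta^\eps[H]}=\frac{s^2}2\,\rho_{h_*}\Bigl[\frac{\varphi_0H^2}{(1+p\varphi_0)^2}\Bigr]+O\bigl(\lambda^{-1/2}+p\bigr).
\]
The part where $\varphi_0>L$ contributes at most $\int_{\varphi_0>L}M\varphi_0$ to the bracket, by the bound on the initial marginal. Proposition~\ref{prop:path} applies to the remaining part. Letting $\eps\to0$ and then $L\to\infty$, we find that the right-hand side tends to $s^2Q[H^2]/2$. This proves Theorem~\ref{theo:fluct}(i). By linearity in $H$, it also proves the convergence of the finite-dimensional laws in (ii).

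\subsection{Tightness}\label{sec:tight}

We apply~\eqref{eq:flux} to $G=q(\gamma)\ind_{t\in I}$. Since $q(\gamma_z^y)\le pAe^{\delta W^-}$, the bounds~\eqref{eq:compare} and~\eqref{eq:c1} give
\begin{equation}\label{eq:NI}
\E\,\tilde\pi^\eps[N_I]=\lambda^{-1}\E_*F_{qN_I}\le C|I| .
\end{equation}
Let $H$ be local in $I$, with $|I|\ge1/\lambda$. We may assume that $c\le1/4$ in the definition of $\sigma$. Then $s=\pm1/\sigma$ satisfies $|s|\le\lambda^{1/4}\le\delta\sqrt\lambda$ for $\eps$ small. By~\eqref{eq:NI}, the first term of~\eqref{eq:split} is at most $Cs^2|I|\le C$. By Lemma~\ref{lem:R}, the second one is at most $Cp$. Hence
\begin{equation}\label{eq:incr}
\E\exp\Bigl(\frac{|\zeta^\eps[H]|}{(\eps+|I|)^c}\Bigr)\le C .
\end{equation}

Take $\phi\in\mathcal C_c^1(\mD)$, normalized so that $|\phi|\le1/2$ and $|v\cdot\nabla_x\phi|\le1$. On the paths of the gas, both $N_I$ and $H_I=\phi(\gamma(t_2))-\phi(\gamma(t_1))$ are local in $I$. Let $\mathcal I_j$ be the partition of $(0,T]$ into $2^j$ equal intervals, and choose $J$ with $1/\lambda\le T2^{-J}<2/\lambda$. For $j\le J$, \eqref{eq:incr} implies
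\[
\E\max_{I\in\mathcal I_j}\bigl(|\zeta^\eps[H_I]|+|\zeta^\eps[N_I]|\bigr)\le C(1+j)(\eps+2^{-j})^c .
\]
For $t\in I=(t_1,t_2]\in\mathcal I_J$, we have $|\phi(\gamma(t))-\phi(\gamma(t_1))|\le|I|+N_I$. With~\eqref{eq:NI}, this gives
\[
|\zeta^\eps_t[\phi]-\zeta^\eps_{t_1}[\phi]|\le|\zeta^\eps[N_I]|+2\lambda^{-1}|\zeta^\eps[1]|+C\lambda^{-1/2}.
\]
Dyadic chaining then yields, for each fixed $j_0$,
\[
\E\sup_{|t-t'|\le T2^{-j_0}}\bigl|\zeta^\eps_t[\phi]-\zeta^\eps_{t'}[\phi]\bigr|\le C\sum_{j=j_0}^J(1+j)(\eps+2^{-j})^c+o(1).
\]
Since $J\le C\log(1/\eps)$, the upper limit of this bound as $\eps\to0$ is at most $C\sum_{j\ge j_0}(1+j)2^{-cj}$, which tends to $0$ as $j_0\to\infty$. The processes are therefore tight in the Skorokhod topology, with continuous limits~\cite[Section 13]{Bill}. This completes the proof of Theorem~\ref{theo:fluct}. \qed

\subsection{Large deviations of the empirical measure}

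\paragraph{Measures on paths.}
We use the following form of the G\"artner--Ellis theorem~\cite[Corollary 4.6.11]{DZ}. Consider random linear forms on a real vector space. Suppose that their rescaled logarithmic Laplace transforms converge to a finite limit, which is differentiable on every finite-dimensional subspace. Then they satisfy a large deviation principle in the algebraic dual, for the topology and the $\sigma$-field generated by the evaluations. The rate function is good, and it is the Legendre transform of the limit.

By Proposition~\ref{prop:cgf}, this applies to $\tilde\pi^\eps$ acting on bounded measurable functions, with rate
\[
\mathcal J(m)=\sup_H\bigl(m[H]-Q[e^H-1]\bigr).
\]
Suppose that $\mathcal J(m)<\infty$. Testing with $H=-nG$, for $G\ge0$ and $n\to\infty$, shows that $m$ is positive. Testing with $H=n\ind_E$ gives $n\,m[\ind_E]\le\mathcal J(m)+e^nQ(E)$. Hence $m$ is a countably additive measure of the form $fQ$. For such a measure, pointwise optimization, using the truncations of $H=\log f$, gives $\mathcal J(m)=\mathrm{Ent}(m)$. The principle therefore restricts to $\mM(\mX)$, and it passes to the coarser weak topology. This proves Theorem~\ref{theo:LD}(i).

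\paragraph{Flows of measures.}
Let $\Psi(m)=(m_t)_{t\le T}\in\mathrm{Traj}$. We claim that $\Psi$ is weakly continuous at every $m$ with finite entropy. For each $t$, $m$-almost every path is continuous at $t$, because this is true under $Q$. Hence $t\mapsto m_t$ is continuous. If $m^n\to m$ weakly and $t_n\to t$, the continuous mapping theorem also gives $m^n_{t_n}\to m_t$. Thus $\Psi(m^n)\to\Psi(m)$ uniformly in time, which proves the claim.

The contraction principle requires continuity only at the points of finite rate~\cite[Theorem 4.2.1 and the remarks following it]{DZ}. It gives both bounds of Theorem~\ref{theo:LD}(ii), with the good rate function
\[
\mathbf I(\fm)=\inf\{\mathrm{Ent}(m):\Psi(m)=\fm\}.
\]

\paragraph{Identification of the rate.}
It remains to prove that $\mathbf I=\mathbf\Lambda$. For bounded continuous functions $\psi$ and $\vartheta$, the function
\[
g(s,x,v)=\psi(x+(T-s)v,v)+\int_s^T\vartheta(r,x+(r-s)v,v)\,\dd r
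\]
belongs to $\mathbb B$, and $\{g,\fm\}=\fm_T[\psi]+\int_0^T\fm_s[\vartheta(s)]\,\dd s$. By right continuity, a flow is thus determined by the linear form $\{\cdot,\fm\}$. Moreover $m[H_g]=\{g,\Psi(m)\}$.

On the algebraic dual of $\mathbb B$, define
\[
\mathbf I'(l)=\inf\{\mathrm{Ent}(m):m[H_g]=l(g)\text{ for all }g\in\mathbb B\},
\]
so that $\mathbf I'(\{\cdot,\fm\})=\mathbf I(\fm)$. This function is convex. Its level sets are compact, being continuous images of those of $\mathrm{Ent}$, so it is lower semicontinuous. Its Legendre transform at $g$ is
\[
\sup_m\bigl(m[H_g]-\mathrm{Ent}(m)\bigr)=Q[e^{H_g}-1].
\]
The Fenchel--Moreau theorem gives $\mathbf I=\mathbf\Lambda$, and Theorem~\ref{theo:LD} is proved. \qed

\appendix
\section{Poincar\'e inequality for the initial state}

The following inequality is a known spectral gap estimate for a continuous gas at low activity~\cite{BCC,Wu}. We include the standard coupling proof, since our activity is not homogeneous.

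\begin{lemm}\label{lem:poincare}
Let $\varrho$ be a finite absolutely continuous measure on $\mD$ such that $\varrho(\{|x-x_0|\le\eps\})\le1/2$ for all $x_0$. Let $\xi$ be a Poisson process of intensity $\varrho$, conditioned on the hard sphere exclusion. For every bounded measurable $f$,
\[
\mathrm{Var}\,f(\xi)\le2\int\varrho(\dd z)\ \E\bigl[\,|f(\xi\cup\{z\})-f(\xi)|^2\,\ind_{z\text{ does not overlap }\xi}\bigr].
\]
\end{lemm}

\begin{proof}
Consider the Markov chain in which each particle dies at rate one, and new particles are proposed with intensity $\varrho$ and accepted when they create no overlap. It is reversible for the law of $\xi$, and its Dirichlet form is the integral above. The number of particles is at most some $N_\eps$, so its generator is bounded.

Couple two copies of the chain, with the same proposals and with the same death times for common particles. Let $n_t$ be the number of particles present in only one copy. Each of them dies at rate one. A proposal increases $n_t$ only if it overlaps one of them, which happens at rate at most $n_t/2$. Hence $\E n_t\le2N_\eps e^{-t/2}$.

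The semigroup $\mathcal P_t$ of the chain thus satisfies $\|\mathcal P_tf-\E f\|_\infty\le4N_\eps\|f\|_\infty e^{-t/2}$. The spectral measure of $f-\E f$, for the opposite of the generator, is therefore supported in $[1/2,\infty)$. This is the stated inequality.
\end{proof}

\end{document}
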